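\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Energy identity for $p$-harmonic maps]{Energy identity for $p$-harmonic maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
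Let $2\leqslant k<m$ be integers and let $N$ be a closed manifold. A sequence of $k$-harmonic maps from a domain in $\R^m$ to $N$ with bounded energy can concentrate in codimension $k$:
$$|\nabla u_i|^k\dif x\rightarrow|\nabla u|^k\dif x+\theta\,\Hau^{m-k}\llcorner\Sigma.$$
For $k=2$, Naber--Valtorta showed that $\theta$ is a sum of energies of harmonic spheres. We prove that for every $k$ it is a sum of energies of $k$-harmonic maps $\Sp^k\to N$. This holds for $C^1$ maps into any $N$ and for stationary maps into homogeneous $N$. The identity persists for $C^1$ $p_i$-harmonic maps when $p_i\uparrow k$, and under an entropy condition when $p_i\downarrow k$. The latter case extends Lamm's identity for the Sacks--Uhlenbeck approximation to all dimensions. Without that condition the identity fails, already for maps from $\R^3$ to $\Sp^2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
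Let $N\subset\R^J$ be a smooth closed submanifold, $\Omega\subset\R^m$ a bounded open set, and $k$ an integer with $2\leqslant k<m$. We study limits of critical points of the $p$-energy
$$\int_\Omega e(u),\qquad e(u)=|\nabla u|^p,\quad u\in W^{1,p}(\Omega,N),$$
for $p$ equal or close to $k$. A \emph{$p$-harmonic map} is a weak solution of
\begin{equation}\label{eq}
\dv(|\nabla u|^{p-2}\nabla u)=|\nabla u|^{p-2}A(u)(\nabla u,\nabla u),\tag{*}
\end{equation}
where $A$ is the second fundamental form of $N$. It is \emph{stationary} if
\begin{equation}\label{st}
\int S:DX=0,\qquad S_{ab}=|\nabla u|^p\delta_{ab}-p|\nabla u|^{p-2}\langle\p_au,\p_bu\rangle,\tag{**}
\end{equation}
for all compactly supported Lipschitz vector fields $X$. Solutions of class $C^1$ are stationary \cite{DF,NVV}.

A sequence of stationary $k$-harmonic maps $u_i$ with bounded energy has a subsequence which converges weakly to a map $u$, with
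$$|\nabla u_i|^k\dif x\rightarrow|\nabla u|^k\dif x+\nu.$$
The $k$-energy is conformally invariant in dimension $k$. One therefore expects the \emph{defect measure} $\nu$ to live in codimension $k$, with density a sum of energies of \emph{$k$-harmonic spheres}, that is, of nonconstant $C^1$ $k$-harmonic maps $\Sp^k\to N$. This is the \emph{energy identity}. Wang--Wei \cite{WW} proved it for $C^1$ maps on $k$-dimensional domains, and Naber--Valtorta \cite{NV} proved it for $k=2$. For $3\leqslant k<m$, the earlier results we know of produce one $k$-harmonic sphere from a nonzero defect measure; see C.~Wang \cite{Wang} and Naber--Valtorta--Veronelli \cite{NVV}. We show that such spheres account for all of $\nu$.

\begin{thm}\label{main}
Let $u_i:\Omega\to N$ be $k$-harmonic maps with bounded energy, converging weakly with defect measure $\nu$. Assume that either
\begin{enumerate}[(a)]
\item every $u_i$ is of class $C^1$, or
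\item every $u_i$ is stationary and $N$ is a homogeneous space with an invariant metric.
\end{enumerate}
Then $\nu=\theta\,\Hau^{m-k}\llcorner\Sigma$ is $(m-k)$-rectifiable. For $\Hau^{m-k}$-a.e.\ $x\in\Sigma$ there are finitely many $k$-harmonic spheres $b_1,\dots,b_K$, which are distinct bubbles of the sequence at $x$, such that
\begin{equation}\label{identity}
\theta(x)=\sum_{j=1}^K\int_{\Sp^k}|\nabla b_j|^k.
\end{equation}
\end{thm}

By \emph{distinct bubbles at $x$} we mean the following. Along a subsequence there are points $x_i^j\to x$ and scales $r_i^j\to0$ with
\begin{equation}\label{separated}
\frac{r_i^j}{r_i^l}+\frac{r_i^l}{r_i^j}+\frac{|x_i^j-x_i^l|}{r_i^j+r_i^l}\rightarrow\infty\qquad(j\neq l),
\end{equation}
and $u_i(x_i^j+r_i^j\,\cdot)\to b_j\circ\Pi$ in $C^1_{\rm loc}$ away from finitely many $(m-k)$-planes. Here $\Pi$ is the projection to the normal space of $\Sigma$ at $x$, which is identified conformally with a punctured $\Sp^k$.

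Hypotheses (a) and (b) enter through a single property. Given $\varepsilon_*>0$, call a stationary $p$-harmonic map \emph{$\varepsilon_*$-regular} if it is $C^1$ near every point $x$ with
$$\lim_{r\to0}r^{p-m}\int_{B_r(x)}|\nabla u|^p<\varepsilon_*.$$
Maps of class $C^1$ have this property trivially. Every stationary map has it, with $\varepsilon_*=\varepsilon_*(m,p,N)$, when $N$ is homogeneous (Toro--Wang \cite{TW}) or $p=2$ (Bethuel \cite{Be}). We do not address whether it holds for all stationary maps. Theorem \ref{main} is thus a special case of the next result, in which the exponent may vary.

\begin{thm}\label{general}
Fix $\varepsilon_*>0$. Let $p_i\to k$, and let $u_i:\Omega\to N$ be $\varepsilon_*$-regular stationary $p_i$-harmonic maps with bounded $p_i$-energies. Assume that
\begin{equation}\label{E}
\big(|\nabla u_i|^{p_i}-|\nabla u_i|^k\big)_+\rightarrow0\quad\text{in }L^1_{\rm loc},\tag{E}
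\end{equation}
which is automatic if $p_i\leqslant k$. Then a subsequence converges a.e.\ to a map $u$, with
$$|\nabla u_i|^{p_i}\dif x\to|\nabla u|^k\dif x+\nu,$$
and $\nu$ satisfies the conclusions of Theorem \ref{main}.
\end{thm}

\begin{cor}\label{SU}
Let $m\geqslant3$ and $p_i\downarrow2$. Let $u_i:\Omega\to N$ be smooth critical points of the Sacks--Uhlenbeck functionals $\int(1+|\nabla u|^2)^{p_i/2}$, with bounded energies and
$$(p_i-2)\int_\Omega(1+|\nabla u_i|^2)^{p_i/2}\log(1+|\nabla u_i|^2)\rightarrow0.$$
Then along a subsequence $(1+|\nabla u_i|^2)^{p_i/2}\dif x\to(1+|\nabla u|^2)\dif x+\nu$, where $u$ is the weak limit and $\nu$ satisfies the conclusions of Theorem \ref{main} with $k=2$.
\end{cor}

Condition \eqref{E} cannot be dropped, even for a round target.

\begin{thm}\label{counter}
Let $m\geqslant3$, $\theta>8\pi$, and let $p_i\in(2,9/4]$ tend to $2$. There are $C^1$ $p_i$-harmonic maps $u_i:\R^m\to\Sp^2$ with
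$$|\nabla u_i|^{p_i}\dif x\rightarrow\theta\,\Hau^{m-2}\llcorner(\R^{m-2}\times\{0\}).$$
Harmonic maps $\Sp^2\to\Sp^2$ have energy in $8\pi\mathbb Z$, so \eqref{identity} fails whenever $\theta\notin8\pi\mathbb Z$.
\end{thm}

Bubbling analysis began on surfaces with Sacks--Uhlenbeck \cite{SU}. For their approximation, Lamm \cite{La} proved the energy identity under the entropy condition of Corollary \ref{SU}, and Di Matteo--Lamm \cite{DL} extended it to the $k$-energy on $k$-manifolds. Without such a condition, the identity on surfaces fails for some targets (Li--Wang \cite{LW}) but holds for round spheres (Li--Zhu \cite{LZ}). Theorem \ref{counter} contrasts with the latter result.

Above the conformal dimension, most of what is known concerns $p=2$. Lin \cite{Lin} proved that the defect measure is rectifiable, Lin--Rivi\`ere \cite{LR} obtained the identity for spheres, and Naber--Valtorta \cite{NV} obtained it for all targets. X.~Li \cite{Li} carried their method over to the Ginzburg--Landau approximation. The $W^{2,1}$ estimate for stationary harmonic maps, which also implies the identity, was recently proved in \cite{DWW,Hess}. All of these works treat semilinear equations.

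\subsection{Sketch of the proof}
The plan is the one introduced in \cite{NV} and used in \cite{Li}. After blowing up at a typical point of $\Sigma$, the energy concentrates on a plane $L$. We build an \emph{annular region} around a graph over $L$, reaching down to the first scale at which a bubble appears or the concentration splits. On this region the energy has a tangential, an angular and a radial part. The radial part is the hard one. It is controlled by testing \eqref{st}, at every scale, with a field normal to a submanifold that approximates the graph at that scale.

Three points require a different treatment here.
\begin{itemize}
\item In \cite{NV,Li} the angular energy is estimated through a superconvexity inequality, obtained by differentiating the equation. Equation \eqref{eq} degenerates where $\nabla u=0$, so we do not differentiate it. We test it with $u$ minus its mean over spheres centered on the graph, as is done in the conformal dimension \cite{SU,WW}.
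\item In \cite{NV,Li} the approximating submanifolds solve an Euler--Lagrange equation, which cancels the worst error terms. Ours are mollifications of a single $\delta$-Lipschitz graph. The worst error is then the product of a curvature and a distance between graphs. A square function estimate shows that its sum over all scales is $O(\delta)$.
\item For $p\neq k$ the stationary equation contains an extra term $(k-p)e(u)$. If $p<k$, it has the same sign as the tangential energy, just like the penalty term in \cite{Li}. This forces the relevant scales $r$ to satisfy $r^{p-k}\to1$. If $p>k$ the sign is wrong, and \eqref{E} is needed.
\end{itemize}
Below the annular region the density has dropped by a definite amount, so an induction on the density completes the proof. No theorem of \cite{NV,Li} is used.

\subsection{Outline of the paper}
Section \ref{s:pre} collects the regularity and compactness theory. In Section \ref{s:ann} we construct annular regions and prove Theorem \ref{general}, assuming that they carry little energy. Sections \ref{s:sub}--\ref{s:rad} prove this smallness. Section \ref{s:above} contains the proofs of Corollary \ref{SU} and Theorem \ref{counter}.

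\section{Preliminaries}\label{s:pre}
Put $d=m-k$, and write $x=(y,z)\in\R^d\times\R^k$, $L=\R^d\times\{0\}$, $\Cy_R=B_R^d\times B_1^k$ and $\omega_d=|B_1^d|$. Until Section \ref{s:above}, all maps are $\varepsilon_*$-regular stationary $p$-harmonic maps on bounded open sets, with $|p-k|\leqslant1/4$. Constants may depend on $m,k,N,\varepsilon_*$, but not on $p$. We set
\begin{gather*}
u_{x,r}=u(x+r\,\cdot),\qquad\mu_u=e(u)\dif x,\qquad\Theta(x,r)=r^{p-m}\mu_u(B_r(x)),\\
e_L=|\nabla u|^{p-2}|\nabla_yu|^2,\qquad F(y)=\int_{B_1^k}e(u)(y,z)\dif z.
\end{gather*}
Products such as $e_L$ are understood to vanish where $\nabla u=0$. A subscript $i$ refers to the map $u_i$.

\subsection{$p$-harmonic maps}
By \eqref{st}, $\Theta(x,r)$ is nondecreasing in $r$; see \cite{NVV}. The singular set, consisting of the points near which $u$ is not $C^1$, is closed. It is $\Hau^{m-p}$-null, because $e(u)\in L^1$ and $\Theta\geqslant\varepsilon_*$ on it. We put $\nabla u=0$ there, so that integrals over every slice are defined. We use two standard results.

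\begin{thm}\label{known}
\begin{enumerate}[(1)]
\item There are $\gamma_0,C>0$ such that every solution of \eqref{eq} on $B_1$ with $|\nabla u|\leqslant1$ satisfies $\|\nabla u\|_{C^{0,\gamma_0}(B_{1/2})}\leqslant C$.
\item A $C^1$ $k$-harmonic map $B_1^k\setminus\{0\}\to N$ with finite $k$-energy extends to a $C^1$ $k$-harmonic map on $B_1^k$.
\end{enumerate}
\end{thm}
Part (1) is the interior estimate for the $p$-Laplace system with bounded right side \cite{To,HL,DKS}. Its constants are uniform for $p$ in compact subsets of $(1,\infty)$. Part (2) is due to Duzaar--Fuchs \cite{DF}.

Following \cite{CN,NVV}, define the \emph{regularity scale} $\rho(x)=\rho_u(x)$ as the supremum of those $r$ for which $B_r(x)$ lies in the domain, $u\in C^1(B_r(x))$, and $r|\nabla u|\leqslant1$ on $B_r(x)$. It is $1$-Lipschitz and vanishes exactly on the singular set. Also $\rho_{u_{x,r}}=r^{-1}\rho_u(x+r\,\cdot)$.

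\begin{lem}[{cf.\ \cite{DF}}]\label{epsreg}
For each $\delta\in(0,1]$ there is $\varepsilon(\delta)>0$ with the following property. If $\Theta(x,r)\leqslant\varepsilon(\delta)$, then $u$ is $C^1$ and $r|\nabla u|\leqslant\delta$ on $B_{r/4}(x)$. In particular $\rho(x)\geqslant r/4$.
\end{lem}
\begin{proof}
Take $x=0$ and $r=1$. Monotonicity gives $\Theta(x',t)\leqslant2^m\varepsilon$ for $|x'|<1/2$ and $t\leqslant1/2$. Hence $u\in C^1(B_{1/2})$ if $\varepsilon$ is small. Let $x'$ maximize $(\frac13-|x'|)|\nabla u(x')|$ on $\overline B_{1/3}$. It suffices to show that the maximum is less than $\delta/12$.

If it is not, put $t=\delta/(24|\nabla u(x')|)\leqslant\frac12(\frac13-|x'|)$. Then $v=u_{x',t}$ satisfies $|\nabla v(0)|=\delta/24$ and $|\nabla v|\leqslant\delta/12$ on $B_1$. Theorem \ref{known}(1) gives $\Theta(x',t)\geqslant c(\delta)>0$, which is false for small $\varepsilon$.
\end{proof}

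Put $\varepsilon_1=\varepsilon(1)/\omega_d$, and write $E(b)=\int_{\R^k}|\nabla b|^k$. A nonconstant $C^1$ $k$-harmonic map $b:\R^k\to N$ has $E(b)\geqslant\varepsilon_1$. To see this, apply Lemma \ref{epsreg} to $(y,z)\mapsto b(z)$ and let $r\to\infty$.

\subsection{Defect measures}
A sequence of maps $u_i$ with exponents $p_i\to k$ is \emph{admissible} on an open set $U$ if, on each compact subset of $U$, the maps are defined for large $i$ and have bounded energies. We call it \emph{convergent} if
\begin{itemize}
\item $\mu_i\to\mu$ as Radon measures;
\item $\min\{\rho_i,1\}$ converges locally uniformly, to a function whose zero set we denote by $\Sigma$;
\item $u_i\to u$ in $C^1_{\rm loc}(U\setminus\Sigma)$.
\end{itemize}
By Theorem \ref{known}(1) and Arzel\`a--Ascoli, every admissible sequence has a convergent subsequence. The limit $u$ is $k$-harmonic off $\Sigma$.

\begin{prop}[{cf.\ \cite{Lin,NVV}}]\label{defect}
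For a convergent sequence, $\theta(x)=\lim_{r\to0}\mu(B_r(x))/(\omega_dr^d)$ exists and is locally bounded. It vanishes off $\Sigma$ and is at least $\varepsilon_1$ on $\Sigma$. Moreover
$$\mu=|\nabla u|^k\dif x+\nu,\qquad\nu=\theta\,\Hau^d\llcorner\Sigma,$$
and $\nu$ is rectifiable. For $\nu$-a.e.\ $x$, the measures $r^{-d}\mu(x+r\,\cdot)$ converge as $r\to0$ to $\theta(x)\Hau^d\llcorner L_x$ for some $d$-plane $L_x$.
\end{prop}
\begin{proof}
Monotonicity passes to the limit, so $r^{-d}\mu(B_r(x))$ is nondecreasing. This gives the first assertion. Off $\Sigma$ the measure $\mu$ has the continuous density $|\nabla u|^k$, so $\theta=0$. If $x\in\Sigma$ and $r$ is fixed, Lemma \ref{epsreg} gives $\Theta_i(x,r)>\varepsilon(1)$ for large $i$. Hence $\theta(x)\geqslant\varepsilon_1$.

It follows that $\nu=\mu\llcorner\Sigma$ is locally comparable to $\Hau^d\llcorner\Sigma$, and that $\Sigma$ is Lebesgue null. Since $|\nabla u|^k\in L^1_{\rm loc}$, we have $r^{-d}\int_{B_r(x)}|\nabla u|^k\to0$ for $\Hau^d$-a.e.\ $x$. So $\nu$ has the positive finite $d$-density $\theta$ almost everywhere. Such a measure is rectifiable by Preiss' theorem \cite{Pr}, and the remaining assertions follow.
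\end{proof}

Condition \eqref{E} behaves well under blow-up. If $p\leqslant k$, then $(t^p-t^k)_+\leqslant k-p$ for all $t\geqslant0$. If $p\geqslant k$, $r\leqslant1$ and $v=u_{x,r}$, then
\begin{equation}\label{Escale}
\int_B(|\nabla v|^p-|\nabla v|^k)_+\leqslant r^{-d}\int_{x+rB}(|\nabla u|^p-|\nabla u|^k)_+.
\end{equation}

\begin{defn}
A \emph{flat sequence} of density $\theta>0$ is a convergent admissible sequence on $\R^m$ which satisfies \eqref{E} and has $\mu=\theta\,\Hau^d\llcorner L$.
\end{defn}
For a flat sequence $\Sigma=L$. Thus $\rho_i\to0$ locally uniformly on $L$. On compact sets disjoint from $L$, the $\rho_i$ are eventually bounded below and $\nabla u_i\to0$ uniformly.

Flat sequences arise as follows. Take a convergent sequence satisfying \eqref{E} and a point $x$ as in the last assertion of Proposition \ref{defect}, and rotate $L_x$ to $L$. If $r_i\to0$ slowly enough, a diagonal argument shows that a subsequence of $(u_i)_{x,r_i}$ is flat with density $\theta(x)$.

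\subsection{Symmetries of maps}
\begin{lem}\label{cyl}
Consider a convergent sequence on $\R^m$ with $e_L(u_i)\to0$ in $L^1_{\rm loc}$ and $\mu(B_R^d\times B_R^k)\leqslant M\omega_dR^d$ for all $R$. Then $\Sigma=\R^d\times Z$ for a finite set $Z=\{z_j\}$, and $u(y,z)=b(z)$, where $b$ is constant or a $k$-harmonic sphere. Moreover
$$\mu=\Hau^d\otimes\Big(|\nabla b|^k\dif z+\sum_j\theta_j\delta_{z_j}\Big),\qquad\theta_j\geqslant\varepsilon_1,\qquad E(b)+\sum_j\theta_j\leqslant M.$$
\end{lem}
\begin{proof}
Test \eqref{st} with $\phi\,\p_{y_a}$, where $\phi\in C_c^\infty$. Since $|\nabla u|^{p-1}|\nabla_yu|=(e\,e_L)^{1/2}$, we get $\int\p_{y_a}\phi\dif\mu=0$. Hence $\mu=\Hau^d\otimes\mu'$ with $\mu'(\R^k)\leqslant M$. The density of $\mu$ at $(y,z)$ is $\mu'(\{z\})$, so Proposition \ref{defect} gives the description of $\Sigma$ and $\theta_j$. Off $\Sigma$ we have $\nabla_yu=0$. By Theorem \ref{known}(2) and conformal invariance, $b$ extends over $Z\cup\{\infty\}$.
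\end{proof}

The second assertion of the next lemma is a form of Allard's strong constancy lemma \cite{Al}.

\begin{lem}\label{constancy}
For a flat sequence, $e_L(u_i)\to0$ in $L^1_{\rm loc}(\R^m)$ and $F_i\to\theta$ in $L^1_{\rm loc}(\R^d)$.
\end{lem}
\begin{proof}
Test \eqref{st} with $\phi(x)(0,z)$, where $\phi\geqslant0$. This gives
$$p_i\int\phi\,e_L(u_i)\leqslant|p_i-k|\int\phi\dif\mu_i+C\int|z||\nabla\phi|\dif\mu_i\rightarrow0.$$

Next choose $0\leqslant\chi\in C_c^\infty(B_1^k)$ equal to $1$ near $0$, and put $\tilde F_i=\int\chi\,e(u_i)\dif z$. Then $F_i-\tilde F_i\to0$ in $L^1_{\rm loc}$, and $\tilde F_i\dif y\to\theta\dif y$. Testing \eqref{st} with fields $\chi(z)(\xi(y),0)$ gives
$$\nabla\tilde F_i=\dv g_i+f_i,\qquad|g_i|\leqslant C\int\chi\,e_L(u_i)\dif z,\qquad|f_i|\leqslant C\int|\nabla\chi|\,e(u_i)\dif z.$$
Both $g_i$ and $f_i$ tend to $0$ in $L^1_{\rm loc}$.

Let $\zeta\in C_c^\infty(\R^d)$ and $V_i=\zeta(\tilde F_i-\theta)$. Then $\nabla V_i=\dv(\zeta g_i)+q_i$. The $q_i$ are supported in a fixed compact set, are bounded in $L^1$, and tend to $0$ as distributions. With $\Gamma$ the fundamental solution of the Laplacian on $\R^d$,
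$$V_i=\nabla^2\Gamma*(\zeta g_i)+\nabla\Gamma*q_i.$$
The last term tends to $0$ in $L^1_{\rm loc}$, as one sees by approximating $\nabla\Gamma$ in $L^1_{\rm loc}$ by smooth kernels. The first term on the right is therefore a locally integrable function. The Calder\'on--Zygmund weak $(1,1)$ inequality, applied to its mollifications, shows that it tends to $0$ in measure.

Hence $\tilde F_i\to\theta$ locally in measure. As $\tilde F_i\geqslant0$, bounded convergence gives $(\theta-\tilde F_i)_+\to0$ in $L^1_{\rm loc}$. Together with $\tilde F_i\dif y\to\theta\dif y$, this proves the lemma.
\end{proof}

\subsection{Good slices}
We select slices with the maximal function, as in \cite{Lin}. For a flat sequence, put
$$H_i(y)=|F_i(y)-\theta|+\int_{B_1^k}\Big(e_L(u_i)+(|\nabla u_i|^{p_i}-|\nabla u_i|^k)_+\Big)\dif z.$$
Then $H_i\to0$ in $L^1(B_{11}^d)$. By the maximal inequality, there are $\sigma_i\to0$ and compact sets $G_i\subset B_1^d$ with $|B_1^d\setminus G_i|\to0$ and
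\begin{equation}\label{good}
H_i(y)\leqslant\sigma_i,\qquad\fint_{B_r^d(y)}H_i\leqslant\sigma_i\qquad(y\in G_i,\ 0<r\leqslant10).
\end{equation}
If $p_i\geqslant k$, the singular set is $\Hau^d$-null. In that case we also arrange that $\rho_i>0$ on $G_i\times\overline B{}_1^k$.

\begin{lem}\label{blowup}
Let $x_i=(y_i,z_i)$ with $y_i\in G_i$ and $z_i\to0$. Let $r_i\to0$ satisfy $\limsup r_i^{p_i-k}\leqslant\beta<\infty$. Then $v_i=(u_i)_{x_i,r_i}$ is admissible on $\R^m$ and satisfies \eqref{E}. Lemma \ref{cyl} applies to each of its convergent subsequences with $M=\beta\theta$.
\end{lem}
\begin{proof}
For fixed $R$ and large $i$,
$$\int_{B_R^d\times B_R^k}e(v_i)\leqslant r_i^{p_i-k}r_i^{-d}\int_{B^d_{Rr_i}(y_i)}F_i\leqslant r_i^{p_i-k}(\theta+\sigma_i)\omega_dR^d.$$
In the same way, the integral of $e_L(v_i)$ is at most $r_i^{p_i-k}\sigma_i\omega_dR^d$. Condition \eqref{E} follows from \eqref{Escale} and \eqref{good}.
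\end{proof}

\section{Annular regions and bubbles}\label{s:ann}

\subsection{Annular regions}
Our definition is modeled on \cite[Definition 3.1]{NV}. Lipschitz data and the vertical distance are also used in \cite{DWW}.

\begin{defn}\label{annular}
Let $0<\delta\leqslant1/100$, and let $u$ be defined near $\overline{\Cy}_8$. Given $h:\R^d\to\R^k$ and $\rr:\R^d\to(0,\infty)$, put $s(y,z)=|z-h(y)|$. The set
$$\An=\{(y,z):|y|<2,\ \rr(y)\leqslant s\leqslant1/2\}$$
is a \emph{$(\delta,\Lambda)$-annular region} if the following hold.
\begin{enumerate}
\item[(a1)] $h$ and $\rr$ are $\delta$-Lipschitz, $h=0$ outside $B_2^d$, and $\rr\leqslant5\delta$ on $B_3^d$.
\item[(a2)] $u$ is $C^1$ near $\An$, and $s|\nabla u|\leqslant\delta$ on $\An$.
\item[(a3)] $\int_{B_2^d}F\leqslant\Lambda$, and $\fint_{B^d_{\rr(y)/\delta}(y)}F\leqslant\Lambda$ for all $y\in B_3^d$.
\item[(a4)] $\int_{\Cy_2}e_L\leqslant\delta$.
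\item[(a5)] $|p-k|\leqslant\delta^2$, and $(p-k)\log(1/\rr)\leqslant\delta$ on $B_2^d$.
\end{enumerate}
\end{defn}

The next theorem provides annular regions that stop only where the density drops. As in \cite[Section 3]{Li}, we choose a center and a stopping radius on each slice, and then join a separated family of centers into a graph.

\begin{thm}\label{existence}
Let $u_i$ be a flat sequence of density $\theta$, and let $0<\delta\leqslant1/100$. Fix $\gamma\in(0,1)$ with $\theta\exp(\gamma)\leqslant\theta+\varepsilon_1/2$. For large $i$, the map $u_i$ has a $(\delta,\Lambda)$-annular region with $\Lambda=\Lambda(m,\theta)$. Moreover, there are finitely many points $x_a$ and radii $r_a\in(0,1)$, depending on $i$, such that:
\begin{enumerate}[(1)]
\item $\sum_ar_a^d\leqslant1$.
\item The set $\{y\in G_i,\ s<\rr(y)\}$ is a disjoint union of Borel sets $\mathcal K_a\subset B_{300r_a/\delta}(x_a)$, and $\rr\leqslant204r_a$ on $\mathcal K_a$.
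\item Suppose that, along a subsequence, indices $a=a(i)$ satisfy $|p_i-k|\log(1/r_a)\leqslant\gamma$. Then $(u_i)_{x_a,r_a}$ is admissible on $\R^m$ and satisfies \eqref{E}. A further subsequence converges with defect density at most $\theta-\varepsilon_1/2$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\varepsilon=2^{-m}\varepsilon(\delta/8)$. Let $\ell_i=\exp(-1/(k-p_i))$ if $p_i<k$, and $\ell_i=0$ otherwise. For $y\in G_i$, let $c(y)$ be a minimum point of $\rho_i(y,\cdot)$ on $\overline B{}_1^k$, and let $\rho_*(y)$ be the minimum value. With $\sup\emptyset=0$, define
\begin{align*}
r_*(y)&=\sup\big\{|z-c(y)|:z\in\overline B{}_1^k\setminus\{c(y)\},\ \Theta_i\big((y,z),|z-c(y)|/2\big)\geqslant\varepsilon\big\},\\
r(y)&=\max\{\rho_*(y),\ell_i,r_*(y)\}.
\end{align*}
Since the sequence is flat, $\sup_{G_i}(|c|+r)\to0$. For each $i$, the function $r$ has a positive lower bound on $G_i$.

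\begin{claim}\label{propagate}
The following holds for large $i$. Let $y\in G_i$ and $x'=(y',z')\in\overline{\Cy}_2$, and put $t=|z'-c(y)|$. If $t>r(y)$ and $|y'-y|\leqslant2t/\delta$, then
$$\rho_i(x')\geqslant t/16,\qquad t|\nabla u_i(x')|\leqslant\delta/2.$$
\end{claim}
\begin{proof}[Proof of Claim \ref{propagate}]
By Lemma \ref{epsreg}, it suffices to show that $\Theta_i(x',t/4)\leqslant2^m\varepsilon$. Suppose this fails along a subsequence, for data $y_i,x_i',t_i$. Then $t_i\to0$, since the energy tends to zero away from $L$. Also $t_i>\ell_i$, so $t_i^{p_i-k}\leqslant3$.

Blow up at $(y_i,c(y_i))$ at scale $t_i$. By Lemma \ref{blowup}, a limit measure $\mu$ is invariant under translations along $L$. We may assume that the rescaled points $x_i'$ converge to some $(\hat y,\hat z)$. Since $t_i>r_*(y_i)$, we have $\mu(B_{1/2}(0,\hat z))\leqslant2^{-d}\varepsilon$. By invariance, $\mu(\overline B_{1/4}(\hat y,\hat z))\leqslant2^{-d}\varepsilon$. Hence $\limsup\Theta_i(x_i',t_i/4)\leqslant2^d\varepsilon$, a contradiction.
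\end{proof}

\begin{claim}\label{entropy}
$\sup_{G_i}(p_i-k)_+\log(1/r)\to0$.
\end{claim}
\begin{proof}[Proof of Claim \ref{entropy}]
Take any subsequence with $p_i>k$ and any $y_i\in G_i$. Put $t_i=\rho_*(y_i)>0$, and let $v_i$ be the blow-up at $(y_i,c(y_i))$ at scale $t_i$. Lemma \ref{blowup} applies with $\beta=1$, and we pass to a convergent subsequence. On bounded subsets of $\{0\}\times\R^k$ we eventually have $\rho_{v_i}\geqslant\rho_{v_i}(0)=1$. So $Z=\emptyset$, and the convergence is in $C^1_{\rm loc}(\R^m)$. The limit is not constant, for otherwise $\rho_{v_i}(0)\to\infty$.

Thus $|\nabla v_i|\geqslant c_0>0$ on a fixed ball $B$. By \eqref{good},
$$c_0^k|B|\big((c_0/t_i)^{p_i-k}-1\big)\leqslant C(B)\sigma_i.$$
Therefore $(p_i-k)\log(1/t_i)\to0$. Since $r(y_i)\geqslant t_i$, the claim follows.
\end{proof}

By the Vitali lemma, choose finitely many $y_a\in G_i$, with $r_a=r(y_a)$, such that the balls $B^d_{40r_a/\delta}(y_a)$ are disjoint and the balls $B^d_{200r_a/\delta}(y_a)$ cover $G_i$. The disjoint balls lie in $B_2^d$, which gives (1). Put $c_a=c(y_a)$ and $x_a=(y_a,c_a)$. Then
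$$|c_a-c_{a'}|\leqslant\tfrac\delta2|y_a-y_{a'}|.$$
Indeed, otherwise $t=|c_a-c_{a'}|>20(r_a+r_{a'})$. Claim \ref{propagate}, with $y=y_a$ and $x'=x_{a'}$, would give $\rho_*(y_{a'})\geqslant t/16>r_{a'}$, which is false.

Also $|c_a|\leqslant\delta/2$ for large $i$. By Kirszbraun's theorem, there is a $\delta/2$-Lipschitz map $h$ with $h(y_a)=c_a$ and $h=0$ outside $B_2^d$. Set
$$\rr(y)=\min_a\big(4r_a+\delta|y-y_a|\big).$$
For large $i$, (a1) is clear, (a4) follows from Lemma \ref{constancy}, and (a5) follows from Claim \ref{entropy}.

To check (a2) and (a3), fix $y\in B_3^d$ and an index $a$ attaining the minimum. The ball $B^d_{\rr(y)/\delta}(y)$ lies in $B^d_{2\rr(y)/\delta}(y_a)$, so \eqref{good} and Lemma \ref{constancy} give (a3). Next, $|h(y)-c_a|\leqslant\rr(y)/2$. If $(y,z)\in\An$, then $t=|z-c_a|$ therefore satisfies $t\geqslant s/2\geqslant\rr(y)/2$. Hence $t>r_a$ and $|y-y_a|\leqslant2t/\delta$, and Claim \ref{propagate} gives (a2).

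If $|y-y_a|<200r_a/\delta$, then $\rr(y)\leqslant204r_a$ and $|h(y)-c_a|\leqslant100r_a$. This gives (2).

For (3), apply Lemma \ref{blowup} to $v_i=(u_i)_{x_a,r_a}$. We obtain a limit with
$$E(b)+\sum_j\theta_j\leqslant\theta+\varepsilon_1/2.$$
There is nothing to prove if $Z=\emptyset$, so let $z_1\in Z$. By the choice of $c_a$, we have $\rho_{v_i}(0)\leqslant\rho_{v_i}(0,z_1)\to0$. Thus $0\in Z$, and $r_a>\rho_*(y_a)$ for large $i$. Also $r_a>\ell_i$, because $\gamma<1$. Hence $r_a=r_*(y_a)$.

The definition of $r_*$ now shows that the limit measure charges $\overline B_{3/4}(0,\hat z)$ for some unit vector $\hat z$. This ball misses $L$. So either $b$ is nonconstant or $Z$ has at least two points. In both cases every $\theta_j$ is at most $\theta+\varepsilon_1/2-\varepsilon_1$.
\end{proof}

The following estimate is proved in Sections \ref{s:sub}--\ref{s:rad}.

\begin{thm}\label{vanishing}
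If $\An$ is a $(\delta,\Lambda)$-annular region for $u$, then
$$\int_{\An\cap\Cy_1}e(u)+|p-k|\int_{\Cy_1\cap\{s<\rr\}}e(u)\log\frac1\rr\leqslant C(m,N,\Lambda)\,\delta.$$
\end{thm}

\subsection{Induction on the density}
Energy can be missed by the bubbles in two ways. It can lie where $|\nabla u|$ is much smaller than $1/\rho$, or at scales $\rho$ for which $\rho^{p-k}$ is far from $1$. To measure both, define for $\eta>0$
$$\lambda_u=\min\big\{1,|p-k|\log_+(1/\rho_u)\big\},\qquad\kappa_{u,\eta}=\big(\mathbf 1_{\{\rho_u|\nabla u|<\eta\}}+\lambda_u\big)\mu_u,$$
with $\lambda_u=1$ on the singular set. Then $\kappa_{u,\eta}\leqslant2\mu_u$. For $v=u_{x,r}$, $r\leqslant1$ and a Borel set $B$, scaling gives
\begin{equation}\label{kscale}
0\leqslant\kappa_{u,\eta}(x+rB)-r^{m-p}\kappa_{v,\eta}(B)\leqslant|p-k|\log(1/r)\,\mu_u(x+rB).
\end{equation}

\begin{thm}\label{noneck}
If an admissible sequence satisfies \eqref{E} and $\eta_i\to0$, then $\kappa_i=\kappa_{u_i,\eta_i}$ tends to zero on compact sets.
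\end{thm}
\begin{proof}[Proof assuming Theorem \ref{vanishing}]
We may assume that the sequence converges and that $\kappa_i\to\kappa$. Off $\Sigma$ the $\rho_i$ are locally bounded below, so $\kappa$ vanishes there. Hence $\kappa=g\nu$ with $0\leqslant g\leqslant2$. After shrinking $U$, the defect density is at most $n\varepsilon_1/2$ for some integer $n$. We argue by induction on $n$. If $n=0$, then $\nu=0$ and there is nothing to prove.

Suppose the theorem holds for $n-1$, and that $\kappa\neq0$. Choose a $\nu$-Lebesgue point of $g$ at which $g>0$ and the last assertion of Proposition \ref{defect} holds. Blow up slowly at this point. By \eqref{kscale}, we obtain a flat sequence, still denoted $u_i$, with density $\theta\leqslant n\varepsilon_1/2$ and
\begin{equation}\label{positive}
\liminf_i\kappa_i(\Cy_1)>0.
\end{equation}

Fix $\delta$ and apply Theorem \ref{existence}. By Lemma \ref{constancy}, the energy in $\Cy_1\cap\{y\notin G_i\}$ tends to zero. So does the energy in $\Cy_1\cap\{s>1/2\}$, since $|z|>1/4$ there. Theorem \ref{vanishing} gives
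$$\kappa_i(\Cy_1)\leqslant o(1)+C\delta+\sum_a\kappa_i(\mathcal K_a).$$
Put $\tau_a=|p_i-k|\log(1/r_a)$. As $\rr\leqslant204r_a$ on $\mathcal K_a$, the same theorem and (a5) give
$$\sum_a\tau_a\,\mu_i(\mathcal K_a)\leqslant C\delta.$$
In particular, the indices with $\tau_a>\gamma$ contribute at most $C\delta/\gamma$ to $\sum_a\kappa_i(\mathcal K_a)$.

For the other indices put $v_a=(u_i)_{x_a,r_a}$. By Theorem \ref{existence}(3) and the induction hypothesis, applied along a maximizing choice of $a$,
$$\max_{\tau_a\leqslant\gamma}\kappa_{v_a,\eta_i}(B_{300/\delta})\rightarrow0.$$
These indices satisfy $r_a^{m-p_i}\leqslant3r_a^d$. So \eqref{kscale} yields
$$\sum_{\tau_a\leqslant\gamma}\kappa_i(\mathcal K_a)\leqslant o(1)\sum_ar_a^d+\sum_a\tau_a\,\mu_i(\mathcal K_a)\leqslant o(1)+C\delta.$$
Thus $\limsup\kappa_i(\Cy_1)\leqslant C\delta/\gamma$, with $C$ and $\gamma$ independent of $\delta$. This contradicts \eqref{positive}.
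\end{proof}

\subsection{The energy identity on slices}
Let $u_i$ be flat and let $y_i\in G_i$. A \emph{bubble on the slices $y_i$} consists of points $z_i\to0$ and scales $r_i\to0$ such that $r_i^{p_i-k}\to1$ and $(u_i)_{(y_i,z_i),r_i}$ converges as in Lemma \ref{cyl}, with $b$ nonconstant. Bubbles are \emph{distinct} if they satisfy \eqref{separated}.

\begin{thm}\label{slices}
Let $u_i$ be a flat sequence of density $\theta$, and let $\sigma>0$. For large $i$ there are sets $G_{i,\sigma}\subset G_i$ with $|B_1^d\setminus G_{i,\sigma}|\leqslant\sigma$ and the following property. For any $y_i\in G_{i,\sigma}$, a subsequence has distinct bubbles $b_1,\dots,b_K$ on the slices $y_i$ with $\theta=\sum_jE(b_j)$.
\end{thm}
\begin{proof}
By Theorem \ref{noneck} and a diagonal argument, there are $\eta_n\downarrow0$ and $i_n\uparrow\infty$ such that
$$\mu_i(\Cy_1\cap\{\rho_i|\nabla u_i|<\eta_n\})\leqslant4^{-n}\qquad(n\geqslant1,\ i\geqslant i_n).$$
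There are also $\beta_i\to0$ in $(0,1)$ with $\int_{\Cy_1}\lambda_i\dif\mu_i=o(\beta_i^2)$. Let $G_{i,\sigma}$ consist of those $y\in G_i$ for which
\begin{equation}\label{slicebounds}
\int_{B_1^k}\lambda_i\,e(u_i)\dif z\leqslant\beta_i^2,\qquad\int_{B_1^k}\mathbf 1_{\{\rho_i|\nabla u_i|<\eta_n\}}e(u_i)\dif z\leqslant\frac{2^{1-n}}\sigma\quad\text{whenever }i_n\leqslant i.
\end{equation}
By Chebyshev's inequality, $|B_1^d\setminus G_{i,\sigma}|\leqslant\sigma/2+o(1)$.

Let $y_i\in G_{i,\sigma}$. Consider distinct bubbles $(z_i^j,r_i^j)$, with limits $b_j$ and concentration sets $Z_j$. Put
$$T_R^j=\overline B{}_R^k\setminus\bigcup_{z\in Z_j}B^k_{1/R}(z),\qquad D^j_{i,R}=z_i^j+r_i^jT_R^j.$$
For fixed $R$ and large $i$, the function $\rho_i(y_i,\cdot)$ is comparable to $r_i^j$ on $D^j_{i,R}$. The lower bound holds because $T_R^j$ is compact and misses $Z_j$. The upper bound holds because $b_j$ is nonconstant and $\rho_i$ is $1$-Lipschitz. By \eqref{separated}, the sets $D^j_{i,R}$ are therefore disjoint for large $i$.

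Since $(r_i^j)^{k-p_i}\to1$, the $C^1$ convergence gives
\begin{equation}\label{bubbleenergy}
\int_{D^j_{i,R}}e(u_i)(y_i,z)\dif z\rightarrow\int_{T_R^j}|\nabla b_j|^k.
\end{equation}
As $F_i(y_i)\to\theta$, we get $\sum_jE(b_j)\leqslant\theta$. So there are at most $\theta/\varepsilon_1$ bubbles. Choose a subsequence and a family of distinct bubbles for which their number is largest.

We claim that for each $\eta>0$ there is $R$ such that, for large $i$,
\begin{equation}\label{exhaust}
\rho_i|\nabla u_i|<\eta\quad\text{or}\quad\lambda_i>\beta_i\qquad\text{at each point of }\{y_i\}\times\Big(B_1^k\setminus\bigcup_jD^j_{i,R}\Big).
\end{equation}
If not, then along a subsequence there are $R_i\to\infty$ and $z_i\in B_1^k\setminus\bigcup_jD^j_{i,R_i}$ at which both inequalities fail. Put $r_i=\rho_i(y_i,z_i)>0$. We have $r_i\leqslant|z_i|+o(1)$, and $\nabla u_i\to0$ away from $L$. Hence $z_i\to0$ and $r_i\to0$. Since $\lambda_i(y_i,z_i)\leqslant\beta_i$, also $r_i^{p_i-k}\to1$.

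The blow-ups at $(y_i,z_i)$ at scale $r_i$ have regularity scale $1$ and gradient at least $\eta$ at the origin. By Lemma \ref{blowup}, a subsequence of $(z_i,r_i)$ is a bubble. By maximality it is not distinct from all the others. So along a further subsequence, for some $j$,
$$r_i/r_i^j\to c\in(0,\infty),\qquad(z_i-z_i^j)/r_i^j\to\hat z.$$
The regularity scale of the $j$-th blow-up at $(0,\hat z)$ then tends to $c$, so $\hat z\notin Z_j$. Thus $z_i\in D^j_{i,R}$ for a fixed $R$ and large $i$. This contradiction proves \eqref{exhaust}.

Take $\eta=\eta_n$ and combine \eqref{slicebounds}, \eqref{bubbleenergy} and \eqref{exhaust}. We obtain
$$\theta=\lim F_i(y_i)\leqslant\sum_jE(b_j)+2^{1-n}/\sigma.$$
Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
Pass to a convergent subsequence and apply Proposition \ref{defect}. At $\Hau^d$-a.e.\ $x\in\Sigma$, a slow blow-up gives a flat sequence of density $\theta(x)$. Apply Theorem \ref{slices} to it with $\sigma<\omega_d$. The resulting bubbles are distinct bubbles of the original sequence at $x$, because \eqref{separated} is scale invariant. Finally $E(b_j)=\int_{\Sp^k}|\nabla b_j|^k$ by conformal invariance.
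\end{proof}

\section{Approximating submanifolds}\label{s:sub}
In Sections \ref{s:sub}--\ref{s:rad} we fix a $(\delta,\Lambda)$-annular region. We write $e=e(u)$ and allow constants to depend on $\Lambda$. Note that $|h|\leqslant2\delta$, so $\An\subset\Cy_2$.

Let $\varphi\geqslant0$ be a smooth radial mollifier supported in $B_1^d$, and put $h_t=h*\varphi_t$. The graph $\mathcal T_t$ of $h_t$ replaces the best approximating submanifold of \cite{NV,Li}. By (a1),
\begin{equation}\label{moll}
|h-h_t|\leqslant\delta t,\qquad|Dh_t|+t|D^2h_t|+t^2|D^3h_t|\leqslant C\delta.
\end{equation}

\subsection{The normal field}
Put $w_t(y,z)=z-h_t(y)$. Its derivative is the $k\times m$ matrix $W_t=(-Dh_t,I)$. Define
$$M_t=W_t^{\mathsf T}(W_tW_t^{\mathsf T})^{-1},\qquad P_t=M_tW_t,\qquad Y_t=M_tw_t.$$
Then $P_t(y)$ is the orthogonal projection to the normal space of $\mathcal T_t$ above $y$, and it has rank $k$. Since $M_t$ is a smooth function of $Dh_t$,
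\begin{equation}\label{DY}
|Y_t|\leqslant C|w_t|,\qquad|DY_t-P_t|\leqslant C|D^2h_t||w_t|.
\end{equation}
Both $M_t$ and $W_t^{\mathsf T}$ differ from the inclusion $z\mapsto(0,z)$ by at most $C\delta$.

\subsection{Summing the error over scales}
On the graph of $h$, the error in \eqref{DY} is controlled by $q_t=|D^2h_t||h-h_t|$. This is $O(\delta^2)$ at each scale, but the number of scales is unbounded. Put
$$Q(y)=\int_{\rr(y)}^\infty q_t(y)\frac{\dif t}t.$$

\begin{lem}\label{square}
$\int_{B_2^d}FQ\dif y\leqslant C\delta$.
\end{lem}
\begin{proof}
Let $Q_0=\int_0^\infty q_t\dif t/t$. We first use the elementary $L^2$ form of Dorronsoro's estimate \cite{Do}. Since $\varphi$ is even, $|1-\hat\varphi(\xi)|\leqslant C\min\{|\xi|^2,1\}$. Also $\hat\varphi$ decays rapidly. Hence
$$\int_0^\infty\Big(t^2|\xi|^4|\hat\varphi(t\xi)|^2+t^{-2}|1-\hat\varphi(t\xi)|^2\Big)\frac{\dif t}t\leqslant C|\xi|^2.$$
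Plancherel's theorem now gives
\begin{equation}\label{planch}
\int_{\R^d}Q_0\leqslant\int_0^\infty\!\!\int_{\R^d}\Big(t^2|D^2h_t|^2+t^{-2}|h-h_t|^2\Big)\dif y\frac{\dif t}t\leqslant C\int|Dh|^2\leqslant C\delta^2.
\end{equation}

It remains to insert the weight $F$. The function $R=\rr/\delta$ is $1$-Lipschitz, and $R\leqslant5$ on $B_3^d$. By \eqref{moll}, $q_t$ has Lipschitz constant at most $C\delta^2/t$. So for $y\in B_2^d$ and $|y'-y|<R(y)/5$,
$$Q(y)\leqslant Q_0(y')+C\delta^2R(y)/\rr(y)=Q_0(y')+C\delta.$$
For such pairs, $y'\in B_3^d$ and $\frac45R(y)\leqslant R(y')\leqslant\frac65R(y)$. Average over $y'$, and use Fubini's theorem, (a3) and \eqref{planch}:
\[
\int_{B_2^d}FQ\leqslant C\delta\Lambda+C\int_{B_3^d}Q_0(y')\Big(\fint_{B^d_{R(y')}(y')}F\Big)\dif y'\leqslant C\delta.\qedhere
\]
\end{proof}

\section{Energy decomposition in annular regions}\label{s:dec}
On $\An$, let $n=(0,(z-h(y))/s)$. Let $\nabla_\alpha$ denote the gradient along the spheres $\{y\}\times\p B_s^k(h(y))$. The tangential, angular and radial directions are mutually orthogonal, so
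$$e=e_L+e_\alpha+e_n,\qquad e_\alpha=|\nabla u|^{p-2}|\nabla_\alpha u|^2,\qquad e_n=|\nabla u|^{p-2}|\p_nu|^2.$$
The definition of $S$ gives
\begin{equation}\label{Snn}
-S(n,n)=(p-1)e-p(e_L+e_\alpha).
\end{equation}
For any orthogonal projection $P$ of rank $k$, at every point of the domain, it also gives
\begin{equation}\label{SP}
S:P=(k-p)e+p|\nabla u|^{p-2}|\nabla u\circ(I-P)|^2\geqslant(k-p)e.
\end{equation}

The two ends of $\An$ can be estimated directly.

\begin{lem}\label{layers}
If $y\in B_2^d$ and $\rr(y)\leqslant t_1\leqslant t_2\leqslant1$, then $\int_{\{t_1\leqslant s\leqslant t_2\}}s^{-p}\dif z\leqslant C\log(t_2/t_1)$. Consequently
$$\int_{\An\cap(\{s\leqslant16\rr\}\cup\{s\geqslant\delta\})}e\leqslant C\delta.$$
\end{lem}
\begin{proof}
By (a5), $s^{k-p}\leqslant2$ for $\rr\leqslant s\leqslant1$. Polar coordinates give the first bound. By (a2), the second integral is at most $C\delta^p\log(1/\delta)$, and $p\geqslant7/4$.
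\end{proof}

\section{Smallness of energy in annular regions: angular energy}\label{s:ang}
Put $\An'=\{|y|\leqslant3/2,\ 2\rr\leqslant s\leqslant1/4\}$.

\begin{prop}\label{angular}
$\int_{\An'}e_\alpha\leqslant C\delta$.
\end{prop}
\begin{proof}
For a function $g$ on $\An$, denote its spherical mean by
$$\bar g(y,z)=\fint_{\Sp^{k-1}}g\big(y,h(y)+s(y,z)\omega\big)\dif\omega.$$
The spheres are connected because $k\geqslant2$, so (a2) gives $|u-\bar u|\leqslant\pi\delta$. The function $\bar u$ is locally Lipschitz. By the chain rule and (a1), almost everywhere
$$\nabla_\alpha\bar u=0,\qquad\p_n\bar u=\overline{\p_nu},\qquad\big|\nabla_y\bar u-\overline{\nabla_yu}\big|\leqslant C\delta\,\overline{|\nabla u|}.$$
Hence $|\nabla\bar u|\leqslant(1+C\delta)\overline{|\nabla u|}$. Put $V=(|\nabla_yu|^2+|\p_nu|^2)^{1/2}\leqslant|\nabla u|$. Since $\nabla\bar u$ has no angular component,
\begin{equation}\label{pair}
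|\langle\nabla u,\nabla\bar u\rangle|\leqslant(1+C\delta)\,V\,\overline{|\nabla u|}.
\end{equation}

Choose a Lipschitz cutoff $0\leqslant\chi\leqslant1$ which is a product of functions of $y$, of $s/\rr$ and of $s$. We take it equal to $1$ on $\An'$, compactly supported in $\An$, and such that
$$|\nabla\chi|\leqslant C+Cs^{-1}\mathbf 1_{\{\rr\leqslant s\leqslant2\rr\}}.$$
Test \eqref{eq} with $\chi(u-\bar u)$. The right side of \eqref{eq} contributes at most $C\delta\int\chi e\leqslant C\delta$. By (a2) and Lemma \ref{layers}, the term containing $\nabla\chi$ is at most
$$C\delta^p\int_\An\big(s^{1-p}+s^{-p}\mathbf 1_{\{s\leqslant2\rr\}}\big)\leqslant C\delta.$$
Together with \eqref{pair}, this gives
\begin{equation}\label{tested}
\int\chi e\leqslant(1+C\delta)\int\chi|\nabla u|^{p-2}V\,\overline{|\nabla u|}+C\delta.
\end{equation}

Since $V\leqslant|\nabla u|$, we have $(|\nabla u|^{p-2}V)^{p/(p-1)}\leqslant|\nabla u|^{p-1}V$. The inequalities of Young and Jensen therefore give
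$$|\nabla u|^{p-2}V\,\overline{|\nabla u|}\leqslant\frac{p-1}p|\nabla u|^{p-1}V+\frac1p\,\bar e.$$
As $\chi$ is constant on each sphere, $\int\chi\bar e=\int\chi e\leqslant\Lambda$. So \eqref{tested} becomes
$$\frac{p-1}p\int\chi|\nabla u|^{p-1}(|\nabla u|-V)\leqslant C\delta.$$
Finally, $e_\alpha=|\nabla u|^{p-2}(|\nabla u|^2-V^2)\leqslant2|\nabla u|^{p-1}(|\nabla u|-V)$.
\end{proof}

\section{Smallness of energy in annular regions: radial energy}\label{s:rad}
Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Put $g(\tau)=-\tau\psi'(\tau)$. Then $g\geqslant0$ is supported in $[1,2]$, and $\int g(\tau)\dif\tau/\tau=1$. Let $\zeta\in C_c^\infty(B^d_{3/2})$ satisfy $0\leqslant\zeta\leqslant1$ and $\zeta=1$ on $B_1^d$. For $0<t<\delta$ define
$$\Psi_t(y)=\zeta(y)\,\psi(8\rr(y)/t),\qquad X_t=\Psi_t\,\psi(|w_t|/t)\,Y_t.$$
The field $X_t$ is Lipschitz. Since $\big||w_t|-s\big|\leqslant\delta t$, it is supported in
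\begin{equation}\label{support}
\{|y|\leqslant3/2,\ 4\rr\leqslant t,\ s\leqslant3t\}\subset\Cy_2.
\end{equation}
Integration over the scales will produce the two nonnegative weights
$$\Phi_1=\int_0^\delta\Psi_t\,g(s/t)\frac{\dif t}t,\qquad\Phi_2=\int_0^\delta\Psi_t\,\psi(|w_t|/t)\frac{\dif t}t.$$

\begin{prop}\label{pohozaev}
$-\int\Phi_1S(n,n)+(k-p)\int\Phi_2\,e\leqslant C\delta$.
\end{prop}
\begin{proof}
Write $\hat w=w_t/|w_t|$. By \eqref{DY},
$$DX_t=\Psi_t\,\psi(|w_t|/t)P_t-\Psi_t\,g(|w_t|/t)\,(M_t\hat w)\otimes(W_t^{\mathsf T}\hat w)+O\big((|\nabla\Psi_t|+|D^2h_t|)|w_t|\big).$$
Both $g(|w_t|/t)$ and $g(s/t)$ vanish unless $t/2\leqslant s\leqslant3t$. In that range they differ by at most $C\delta$, and the vectors $M_t\hat w$ and $W_t^{\mathsf T}\hat w$ differ from $n$ by at most $C\delta$. Now use \eqref{SP}, together with the bounds $|w_t|\leqslant2t$ and $|w_t|\leqslant s+|h-h_t|$ on the support of $X_t$. We obtain
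\begin{equation}\label{pointwise}
S:DX_t\geqslant(k-p)\Psi_t\,\psi(|w_t|/t)\,e-\Psi_t\,g(s/t)S(n,n)-C\,\mathfrak E_t\,e.
\end{equation}
Here $\mathfrak E_t$ vanishes outside the set \eqref{support}, and on that set
$$\mathfrak E_t=\delta\,\mathbf 1_{\{t\leqslant2s\}}+t|\nabla\Psi_t|+s|D^2h_t|+q_t.$$

Fix $x=(y,z)$ and integrate the four terms against $\dif t/t$ over the range $\max\{4\rr(y),s/3\}\leqslant t<\delta$.
\begin{itemize}
\item The first term gives at most $\delta\log6$.
\item Since $\rr$ is $\delta$-Lipschitz, $t|\nabla\Psi_t|\leqslant Ct+C\delta\,\mathbf 1_{\{4\rr\leqslant t\leqslant8\rr\}}$. So the second gives at most $C\delta$.
\item By \eqref{moll} the third term is at most $C\delta s/t$. As $t\geqslant s/3$, it gives at most $C\delta$.
\item The fourth gives at most $Q(y)$.
\end{itemize}
By (a3) and Lemma \ref{square}, it follows that
$$\int_0^\delta\!\!\int\mathfrak E_t\,e\dif x\frac{\dif t}t\leqslant\int_{B_2^d}F\,(C\delta+Q)\dif y\leqslant C\delta.$$
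By \eqref{st}, the left side of \eqref{pointwise} has integral zero for each $t$. Integrating \eqref{pointwise} in $x$ and against $\dif t/t$ proves the proposition. Fubini's theorem applies because $\rr$ has a positive lower bound on $B_2^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Only scales $t\in[s/2,s]$ contribute to $\Phi_1$. Hence $0\leqslant\Phi_1\leqslant1$, and $\Phi_1$ vanishes outside $\An'$. Also $\Phi_1=1$ where $|y|<1$ and $16\rr\leqslant s\leqslant\delta$. Propositions \ref{pohozaev} and \ref{angular}, together with \eqref{Snn} and (a4), give
\begin{equation}\label{final}
(p-1)\int\Phi_1e+(k-p)\int\Phi_2e\leqslant p\int_{\An'}(e_L+e_\alpha)+C\delta\leqslant C\delta.
\end{equation}

The weight $\Phi_2$ is supported in $\Cy_2$, where it is at most $\log(1/\rr)$. If $|y|<1$ and $s<\rr$, its integrand equals $1$ for $8\rr\leqslant t<\delta$. So at such points
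\begin{equation}\label{Phi2}
\Phi_2\geqslant\log(1/\rr)-\log(8/\delta).
\end{equation}

Suppose $p\leqslant k$. Then both terms on the left of \eqref{final} are nonnegative, so each is at most $C\delta$. By \eqref{Phi2} and $|p-k|\leqslant\delta^2$, the second term in the theorem is at most $C\delta$.

Suppose $p>k$. Then (a5) bounds the second term in the theorem by $\Lambda\delta$. It also gives $(p-k)\int\Phi_2e\leqslant\Lambda\delta$.

In both cases $\int\Phi_1e\leqslant C\delta$. Lemma \ref{layers} accounts for the rest of $\An\cap\Cy_1$.
\end{proof}

\section{Exponents above the conformal one}\label{s:above}
In this section $\mathrm i$ denotes the imaginary unit.

\subsection{The Sacks--Uhlenbeck approximation}
\begin{proof}[Proof of Corollary \ref{SU}]
Define $U_i:\Omega\times(0,1)\to N\times\Sp^1$ by $U_i(x,t)=(u_i(x),\exp(\mathrm it))$. Then $|\nabla U_i|^2=1+|\nabla u_i|^2$ does not depend on $t$, so the $\Sp^1$-component of \eqref{eq} holds. The $N$-component is the Euler--Lagrange equation of $u_i$. Thus $U_i$ is a smooth $p_i$-harmonic map. It satisfies \eqref{E}, because $\tau^p-\tau^2\leqslant(p-2)\tau^p\log\tau$ for $\tau\geqslant1$.

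Theorem \ref{general} now applies in dimension $m+1$, and the defect measure has the form $\nu\otimes\dif t$. Where this measure has a tangent plane, the plane has the form $L_x\times\R$, and $\nu$ has tangent plane $L_x$ at $x$ with the same multiplicity. So $\nu$ is rectifiable with the same density. The $\Sp^1$-components become constant under blow-up, so the bubbles of $U_i$ are bubbles of $u_i$. Their centers lie on a common normal slice and hence share their $t$-coordinate. They therefore remain distinct.
\end{proof}

\subsection{Failure of the identity without \eqref{E}}
The example is a bubble that rotates in the target as one moves along $L$. The rotation keeps it from spreading out, and this gives an entire solution that we can rescale freely.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $2<p\leqslant9/4$, write $z=r\exp(\mathrm i\vartheta)$, and put $\phi=\vartheta+y_1$. We look for a map
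$$u=\big(\sin f(r)\exp(\mathrm i\phi),\ \cos f(r)\big)\in\Sp^2\subset\mathbb C\times\R.$$
Here $f$ is continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$, with $f(0)=\pi$ and $f(\infty)=0$. The energy of $u$ on each slice $\{y\}\times\R^2$ is
$$I_p(f)=2\pi\int_0^\infty\big(f'^2+(1+r^{-2})\sin^2f\big)^{p/2}r\dif r.$$
Let $j_p=\inf I_p$.

\emph{Upper bound.} The Lipschitz function $f_\tau=2\arctan(\tau(1-r)_+/r)$ satisfies
$$I_2(f_\tau)=8\pi+2\pi\int_0^1\big((f_\tau'+r^{-1}\sin f_\tau)^2+\sin^2f_\tau\big)r\dif r.$$
On $(0,1)$ we have $f_\tau'+r^{-1}\sin f_\tau=-2\tau r/(r^2+\tau^2(1-r)^2)$, so $I_2(f_\tau)\to8\pi$ as $\tau\to0$. For fixed $\tau$, the quantity $I_p(f_\tau)$ is continuous in $p$. Hence $j_p$ is bounded, and $\limsup_{p\downarrow2}j_p\leqslant8\pi$.

\emph{Existence of a minimizer.} Since $(f'^2+\sin^2f)^{p/2}\geqslant|f'|\sin^2f$,
\begin{equation}\label{decay}
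\Big|\int_0^{f(R)}\sin^2\tau\dif\tau\Big|\leqslant\frac{I_p(f)}{2\pi R}.
\end{equation}
For a minimizing sequence, the functions $f(|z|)$ have gradients bounded in $L^p(\R^2)$. As $p>2$, a subsequence converges locally uniformly. The condition at $0$ is preserved, and by \eqref{decay} so is the condition at infinity. By lower semicontinuity the limit $f$ is a minimizer. In particular $j_p>0$.

\emph{Tail estimate.} By \eqref{decay}, $|f|\leqslant1$ on $[R,\infty)$ once $R$ exceeds a constant independent of $p$. Since $2\pi\int|\sin f|^pr\dif r\leqslant j_p$, there is $R'\in[R,2R]$ with $|f(R')|^p\leqslant C/R^2$. Replace $f$ on $[R',\infty)$ by $f(R')(1+R'-r)_+$. By minimality,
\begin{equation}\label{tail}
\int_{\{|z|>2R\}}|\nabla u|^p\dif z\leqslant CR'|f(R')|^p\leqslant C/R.
\end{equation}

\emph{The equation.} The map $u$ is continuous, lies in $W^{1,p}_{\rm loc}(\R^m)$, and equals $(0,-1)$ on $L$. For continuous, compactly supported $\xi\in W^{1,p}$, put
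$$\mathcal I(\xi)=\int|\nabla u|^{p-2}\langle\nabla u,\nabla\xi\rangle-|\nabla u|^p\langle u,\xi\rangle.$$
We must show that $\mathcal I(\xi)=0$. This quantity depends only on the tangential part $\xi-\langle\xi,u\rangle u$.

First let $\xi$ be tangent and supported away from $L$. Write
$$\xi=\xi_1\big(\cos f\exp(\mathrm i\phi),-\sin f\big)+\xi_2\big(\mathrm i\exp(\mathrm i\phi),0\big).$$
Since $\nabla f\cdot\nabla\phi=0$, we find
$$\mathcal I(\xi)=\int|\nabla u|^{p-2}\Big(f'\p_r\xi_1+(1+r^{-2})\xi_1\sin f\cos f+\sin f\,\big(r^{-2}\p_\vartheta\xi_2+\p_{y_1}\xi_2\big)\Big).$$
All coefficients depend only on $r$, so the $\xi_2$ terms integrate to zero. The remaining terms are a multiple of the first variation of $I_p$ in the direction $\iint\xi_1\dif\vartheta\dif y$, which vanishes.

For general $\xi$, consider the circle action that rotates $z$ and the first factor of the target by the same angle. It preserves $u$, and hence $\mathcal I$. After averaging, we may assume that $\xi$ is equivariant. Then $\xi$ is parallel to $u$ on $L$, so its tangential part $\xi'$ vanishes on $L$. The fields $(1-\tau/|\xi'|)_+\xi'$ are supported away from $L$, and they converge to $\xi'$ uniformly and in $W^{1,p}$ as $\tau\to0$. Hence $\mathcal I(\xi)=0$.

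Thus $u$ is a continuous $p$-harmonic map. Locally it has small range, so it is of class $C^1$ \cite{FR,HL}. We denote it by $u^{(p)}$.

\emph{Rescaling.} Put $t_i=(j_{p_i}/\theta)^{1/(p_i-2)}$ and $u_i(x)=u^{(p_i)}(x/t_i)$. Since $\limsup j_{p_i}<\theta$, we have $t_i\to0$. On every slice, $u_i$ has energy $t_i^{2-p_i}j_{p_i}=\theta$. For fixed $r_0>0$, \eqref{tail} shows that the part in $\{|z|>r_0\}$ is at most $Ct_i^{3-p_i}/r_0$, which tends to zero. Therefore $|\nabla u_i|^{p_i}\dif x\to\theta\,\Hau^{m-2}\llcorner L$.
\end{proof}

\end{document}
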